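# Crossover from Kardar-Parisi-Zhang superdiffusion to diffusion in perturbed Heisenberg chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spin in the infinite-temperature Heisenberg chain spreads with the Kardar-Parisi-Zhang (KPZ) exponent $z=3/2$. This has been observed with cold atoms and recently proved, but the proofs apply to the exactly integrable chain. We prove matching upper and lower bounds when integrability is broken. Under dephasing at rate $\gamma$, the diffusivity averaged over a time $t$ is $\min(t,1/\gamma)^{1/3+o(1)}$, uniformly up to infinite time. The diffusion constant therefore diverges as $\gamma^{-1/3+o(1)}$. SU(2)-symmetric noise at rate $\nu$ preserves $z=3/2$ until the much later time $\nu^{-3}$, and this scale is sharp. A coherent interchain coupling $J_\perp$ preserves it at least until $1/J_\perp$. The main new tool is a bound on an out-of-time-order commutator, obtained by counting dimensions.

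---

A conserved density in a many-body system usually obeys a diffusion equation at long times. The spin-1/2 Heisenberg chain is an exception: at infinite temperature its magnetization spreads as $t^{1/z}$ with the KPZ exponent $z=3/2$ [1,2]. Wei *et al.* [3] observed this exponent in the relaxation of domain walls in an optical lattice. They also found that it tolerates weak coupling between chains and gives way to diffusion at stronger coupling.

The integrable chain is now much better understood. Its higher cumulants depart from KPZ predictions [4], but the exponent is a theorem. Takasan [5] proved that the second moment of the spin correlation grows as $t^{4/3+o(1)}$, and treated the crossover in the anisotropy. Other recent manuscripts report the same exponent, two of them with a prefactor [6]. Away from integrability, the known crossover laws rest on scaling arguments and numerics. These predict a diffusion constant $\gamma^{-1/3}$ under dephasing [7,8], and a far longer lifetime of superdiffusion when the perturbation respects SU(2) [8–11].

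Here we prove three results for the perturbed dynamics. First, we establish the dephasing law, together with the whole crossover that leads to it. Second, we determine the lifetime of superdiffusion under symmetric noise. Third, we show that $z=3/2$ holds over a long window in the closed two-dimensional model of Ref. [3]. No hydrodynamic or quasiparticle assumption is used.

### Model and observable

We consider an array of spin-1/2 chains, in units of the exchange along the chains,

$$H=\sum_{x,y}\big(\mathbf S_{x,y}\cdot\mathbf S_{x+1,y}+J_\perp\,\mathbf S_{x,y}\cdot\mathbf S_{x,y+1}\big).\tag{1}$$

The overall sign of $H$ is immaterial at infinite temperature. Observables evolve with the Lindblad generator

$$\mathcal LO=i[H,O]+\gamma\sum_r(\sigma^z_rO\sigma^z_r-O)+\nu\sum_b(P_bOP_b-O).\tag{2}$$

Here $r$ runs over sites, $b$ runs over bonds along the chains, and $P_b$ swaps the two spins on $b$. The rate $\gamma$ describes a fluctuating local field, which breaks SU(2). The rate $\nu$ describes a fluctuating exchange, which does not.

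Let $\langle\cdot\rangle$ be the normalized trace. The squared width of the spin correlation along the chains is

$$\Sigma^2(t)=4\sum_{x,y}x^2\,\langle S^z_{x,y}(t)S^z_{0,0}\rangle .$$

In linear response to a domain wall of contrast $\eta$, the quantity $\eta\Sigma^2(t)$ is the polarization transfer of Ref. [3], summed over all cuts of a chain. We define the diffusivity on the time scale $1/\lambda$ by

$$D(\lambda)=\frac{\lambda^2}{2}\int_0^\infty e^{-\lambda t}\,\Sigma^2(t)\,dt .\tag{3}$$

Diffusion gives a constant $D$, while $z=3/2$ gives $D\propto\lambda^{-1/3}$.

### Crossover from superdiffusion to diffusion

**Theorem.** *For every $\varepsilon>0$ there is $\Gamma_0>0$ with the following property. Let $\lambda>0$ and $\gamma,\nu\ge0$, and put $\Gamma=\lambda+\gamma$. If*

$$\Gamma\le\Gamma_0,\qquad |J_\perp|\le\Gamma,\qquad \nu\le\Gamma^{1/3},$$

*then*

$$\Gamma^{-1/3+\varepsilon}\le D(\lambda)\le\Gamma^{-1/3-\varepsilon}.\tag{4}$$

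For a single dephased chain, Eq. (4) gives $z=3/2$ when $1\ll t\ll1/\gamma$. The bounds are uniform as $\lambda\to0$, so they also control the infinite-time limit. Every limit point of $D(\lambda)$ equals $\gamma^{-1/3+o(1)}$ as $\gamma\to0$. Arbitrarily weak dephasing thus restores diffusion, with the exponent predicted in Refs. [7,8].

### Breaking integrability while keeping SU(2) symmetry

With exchange noise alone, the theorem gives $z=3/2$ up to $t=\nu^{-3}$. This scale cannot be improved, because an elementary estimate (Sec. IV) gives

$$D(\lambda)\le\nu+\frac1{4\nu}\tag{5}$$

for all parameters. Finite diffusion in this model was argued for in Ref. [12]. The lifetime $\nu^{-3}$ is the one proposed in Ref. [9], where it appears as the inverse sixth power of the noise amplitude.

Without any noise, the theorem gives $z=3/2$ in the two-dimensional model for $1\ll t\le1/|J_\perp|$.

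These scales agree with the kinetic picture of Refs. [2,8], which the proof does not use. In that picture, transport at time $t$ is due to quasiparticles associated with the length $\ell=t^{2/3}$. Dephasing destroys them at rate $\gamma$, and symmetric noise only at rate $\nu/\ell$.

### A dressed current of low weight

Consider one chain, with $\mathcal A_0=i[H,\cdot]$ and spin current $\mathbf j_x=\mathbf S_x\times\mathbf S_{x+1}$. Write $\|O\|^2=\langle O^\dagger O\rangle$. The proof in Ref. [5] splits the current into a time derivative and a small remainder. The operator under the derivative extends over about $\ell$ sites.

This does not by itself control noise. Dephasing damps a Pauli string at a rate that grows with its weight, the number of sites on which it acts, and that weight could be as large as $\ell$. We show that the splitting can be chosen so that each site has only a weak influence on it. We measure influence by

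$$\mathcal E(O)=\sum_x\Big(\sum_\alpha\|[\sigma^\alpha_x,O]\|^2+\ell\,\|[P_x,O]\|^2\Big),$$

where $P_x$ swaps sites $x$ and $x+1$.

Fix an integer $q\ge1$ and let $\ell=\kappa^{2q^2}$, with $\kappa$ a large integer. We write $X\lesssim Y$ if $X\le\ell^{c/q}Y$ for all large $\kappa$, where $c$ is an absolute constant. A subscript $x$ denotes translation by $x$.

**Proposition.** *There is a Hermitian, traceless vector operator $\mathbf g$, supported on $[-w,0]$ with $\ell\le w\lesssim\ell$, such that $g^z$ is real in the $\sigma^z$ basis and $\hat{\mathbf j}=\mathbf j_0+\mathcal A_0\mathbf g$ satisfies*

$$\sum_x|\langle\hat\jmath^{\,z}_x\,\hat\jmath^{\,z}_0\rangle|\lesssim1/\ell ,\tag{6}$$

$$\mathcal E(g^z)\lesssim\ell .\tag{7}$$

A bound of the type (6), and the idea of averaging over auxiliary spins of many sizes, are due to Refs. [5,6]. We prove it in full because we need a version in which all auxiliary spins are different. The bound (7) is the new step.

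The theorem follows from the Proposition and two variational inequalities. For the lower bound at infinite time, the test operator must not leak into operators that are diagonal in the $\sigma^z$ basis, since dephasing does not damp those. A dressed Yangian generator has this property exactly.

### Discussion and Conclusion

The exponent $z=3/2$ survives weak breaking of integrability, and the symmetry of the noise decides for how long. The lifetime is $\gamma^{-1}$ for dephasing and $\nu^{-3}$ for symmetric noise. For dephasing, the same exponent also fixes the diffusion constant that eventually emerges.

The results have several limits. They determine exponents but not prefactors, and they concern the time average (3) in linear response. At the integrable point itself, Refs. [5,6] are sharper. The window $1/|J_\perp|$ is sufficient, but we do not show that it is optimal. Static SU(2)-invariant perturbations within a chain, such as Bose-Hubbard corrections, are not covered. Whether the scaling function is exactly that of KPZ remains open.

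### References

1. M. Ljubotina, M. Žnidarič, and T. Prosen, Nat. Commun. **8**, 16117 (2017); Phys. Rev. Lett. **122**, 210602 (2019).
2. S. Gopalakrishnan and R. Vasseur, Phys. Rev. Lett. **122**, 127202 (2019).
3. D. Wei *et al.*, Science **376**, 716 (2022); arXiv:2107.00038.
4. E. Rosenberg *et al.*, Science **384**, 48 (2024).
5. K. Takasan, arXiv:2612.51189.
6. procrastinine, *Superdiffusion with z = 3/2 in rational spin chains*; TheorySwampland, *Spin transport moments and a reversible fluctuation flow in the infinite-temperature XXX chain*; S. Cao, X. Yu, and X. Li, Hexagon 2612.10412. All three are cited as described in Ref. [5].
7. M. Žnidarič, J. J. Mendoza-Arenas, S. R. Clark, and J. Goold, arXiv:1609.09367.
8. J. De Nardis, S. Gopalakrishnan, R. Vasseur, and B. Ware, Phys. Rev. Lett. **127**, 057201 (2021).
9. C. McCarthy, S. Gopalakrishnan, and R. Vasseur, arXiv:2402.18661.
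10. A. J. McRoberts and R. Moessner, arXiv:2402.18662.
11. K. Wang and J. E. Moore, arXiv:2501.08866.
12. P. W. Claeys, A. Lamacraft, and J. Herzog-Arbeitman, Phys. Rev. Lett. **128**, 246603 (2022).
13. P. P. Kulish, N. Yu. Reshetikhin, and E. K. Sklyanin, Lett. Math. Phys. **5**, 393 (1981).
14. B. Sutherland, J. Math. Phys. **11**, 3183 (1970).
15. A. Pressley and G. Segal, *Loop Groups* (Oxford, 1986).
16. D. Poulin, Phys. Rev. Lett. **104**, 190401 (2010).
17. C. Landim, J. Quastel, M. Salmhofer, and H.-T. Yau, Commun. Math. Phys. **244**, 455 (2004); C. Bernardin and S. Olla, J. Stat. Phys. **145**, 1224 (2011).
18. T. Prosen, Phys. Rev. E **89**, 012142 (2014).

---

## Supplementary Information

Sections I–III concern one infinite chain, for which $\mathcal A_0\mathbf S_x=\mathbf j_{x-1}-\mathbf j_x$. We use the inner product $(O,O')=\langle O^\dagger O'\rangle$, and $\mathbb E_I$ is the normalized trace over everything outside $I$. In estimates, a vector operator stands for one Cartesian component. A quantity is *negligible* if it is $O(\kappa^{-p})$ for every $p$ at fixed $q$.

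### I. Auxiliary spins

#### A. Gates

An auxiliary spin $\mathbf L$ of dimension $n=2s+1\ge3$ couples to a spin 1/2 through

$$R=\frac{1+2\boldsymbol\sigma\cdot\mathbf L}{n},\qquad \theta(u)=\frac{2u+inR}{2u+in}.$$

Here $R^2=1$, $\theta(0)=R$ and $\theta(u)^{-1}=\theta(-u)$. We write $R_x$ when the spin 1/2 is site $x$. In $\theta(u)$ it is an extra spin, called the *probe*.

For two auxiliary spins, $\theta\theta'$ and $\theta'\theta$ differ only in the sign of a term proportional to $\boldsymbol\sigma\cdot(\mathbf L\times\mathbf L')$. The operator $\mathbf L\times\mathbf L'$ changes the total spin of the pair by $\pm1$. Let $\mathcal R$ be the unitary that equals $+1$ and $-1$ alternately on successive values of that total spin. Then

$$\mathcal R\,\theta(u)\theta'(u)\,\mathcal R^{-1}=\theta'(u)\theta(u).\tag{S1}$$

This is the Yang-Baxter equation [13]. It also holds when the second spin is a site $x$. In that case $\mathcal R=R_x$ and $\theta'(u)\propto u+iP$, where $P$ swaps the probe with $x$.

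A *stack* is an ordered list of $N$ auxiliary spins. Define

$$T=\theta_1\cdots\theta_N,\qquad \tilde T=\theta_N\cdots\theta_1,\qquad U_x=R_{N,x}\cdots R_{1,x}.$$

Thus $U_x$ is $\tilde T(0)$ with site $x$ as the probe. Let $U_x'$ be the corresponding $u$-derivative. Iterating (S1) gives $(u+iP)\tilde T(u)U_x=U_x\tilde T(u)(u+iP)$. Its derivative at $u=0$ is the Sutherland relation [14],

$$[P_x,U_{x+1}U_x]=i\,(U_{x+1}U_x'-U_{x+1}'U_x).\tag{S2}$$

To *pull back* $X$ through the sites $b,b-1,\dots,a$ means to form $U^\dagger XU$ with $U=U_b\cdots U_a$.

#### B. Locality

Let $\mathcal CX=\sum_\alpha[L^\alpha,[L^\alpha,X]]$. We say that $X$ has *rank* $l$ in $\mathbf L$ if $\mathcal CX=c_lX$, where $c_l=l(l+1)$ and $0\le l<n$. Rank zero means that $X$ acts trivially on $\mathbf L$.

**Lemma 1.** *Take one auxiliary spin, and pull $X$ back through $d$ sites on which it acts trivially. The part of the result with nonzero rank has norm at most $\sqrt n\,e^{-d/n^2}\|X\|$.*

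*Proof.* For $X$ of rank $l$ and one site, expanding the product gives

$$RXR=\Big(1-\frac{2c_l}{n^2}\Big)X+\frac1{n^2}\sum_\alpha\sigma^\alpha\,(2+c_l-\mathcal C)\{L^\alpha,X\}.\tag{S3}$$

The antiautomorphism $\mathbf L\to-\mathbf L$ acts as $(-1)^l$ on rank $l$. Hence $\{L^\alpha,X\}$ contains only the ranks $l\pm1$. Let $k_\pm\|X\|^2$ be their squared norms, summed over $\alpha$. The parallelogram law gives $k_++k_-=n^2-1-c_l$.

By (S3), the fractions of the squared norm that move to ranks $l\pm1$ are

$$p_+=4l^2k_+/n^4,\qquad p_-=4(l+1)^2k_-/n^4 .$$

Unitarity gives $p_++p_-=1-(1-2c_l/n^2)^2$. Solving the two linear equations for $k_\pm$ yields

$$p_--p_+=\frac{4c_l(n^2+c_l)}{(2l+1)n^4}\ge\frac{2l}{n^2}.$$

Different initial ranks do not interfere, because $R$ is rotation invariant. The mean rank, weighted by squared norm, therefore shrinks by at least a factor $1-2/n^2$ per site. It starts below $n$, and it bounds the weight of the nonzero ranks. ∎

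By Lemma 1, pull-backs converge as $a\to-\infty$ to operators on the chain alone. For a local operator $O$, call the limit $\Phi_nO$. Call $\boldsymbol\Lambda_{n,x}$ the limit for $\mathbf L$ pulled back from site $x$. These have the following properties.

**(a)** $\Phi_n$ extends to a trace-preserving automorphism that commutes with rotations and translations. Its inverse is its mirror image, $O\mapsto\lim UOU^\dagger$.

**(b)** Let $O$ be supported in $[a,b]$, where either end may be infinite. Then $\Phi_nO$ is supported in $(-\infty,b]$. It lies within $\sqrt n\,e^{-d/n^2}\|O\|$ of an operator supported in $[a-d,b]$. The mirror statement holds for $\Phi_n^{-1}$.

**(c)** $\Phi_{n_1}\cdots\Phi_{n_N}$ is the pull-back with the corresponding stack. The maps commute with each other, by (S1) at $u=0$.

**(d)** For one spin, (S2) reads $[P_x,R_{x+1}R_x]=(2/n)(R_{x+1}-R_x)$. This telescopes, so $U$ commutes with $H$ up to end terms, and $\Phi_n$ commutes with $\mathcal A_0$.

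Spin conservation gives $\Phi_n\mathbf S_x=\mathbf S_x+\boldsymbol\Lambda_{n,x-1}-\boldsymbol\Lambda_{n,x}$. Applying $\mathcal A_0$ shows that $\Phi_n\mathbf j_x-\mathbf j_x-\mathcal A_0\boldsymbol\Lambda_{n,x}$ is independent of $x$. It is traceless and localized near $x$, so it vanishes, as in Ref. [5]. Iterating,

$$\Phi_{n_1}\cdots\Phi_{n_N}\mathbf j_0-\mathbf j_0=\mathcal A_0\sum_{a=1}^N\Phi_{n_1}\cdots\Phi_{n_{a-1}}\boldsymbol\Lambda_{n_a,0}.\tag{S4}$$

### II. Suppression of the current

#### A. Large auxiliary spins

**Lemma 2.** *Take a stack with dimensions at least $n$. Let $X$ act trivially on site $x$ and have rank at most $d\ge1$ in each auxiliary spin. Write $U_x^\dagger XU_x=\mathcal TX+\sum_\alpha\sigma_x^\alpha\,\mathcal T_\alpha X$. Then each rank rises by at most 2, and*

$$\|\mathcal T_\alpha X\|\le C\frac{Nd}{n}\|X\|,\qquad\|\mathcal TX-X\|\le C\Big(\frac{Nd}{n}\Big)^2\|X\|.$$

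*The same holds for $U_xXU_x^\dagger$.*

*Proof.* The statement about ranks holds because each gate is linear in its $\mathbf L$. Put $Z_a=R_aXR_a-X$ and $V_a=R_{a-1}\cdots R_1$. Then $U_x^\dagger XU_x-X=\sum_aV_a^\dagger Z_aV_a$, and $\|Z_a\|=\|[R_a,X]\|\le4d\|X\|/n$. This gives the first bound.

For the second, test against $X'$ of rank at most $d+2$ that acts trivially on $x$:

$$(X',\mathcal TX-X)=\sum_a\big[(X',Z_a)+(V_aX'V_a^\dagger-X',Z_a)\big].$$

Relative to $\|X\|\|X'\|$, the first term in the bracket is $O(d^2/n^2)$ by (S3). The second is $O(Nd^2/n^2)$ by the estimate just proved. ∎

**Lemma 3.** *Let $\Phi$ be a product of $N$ maps with dimensions at least $n$.*

*(i) $\|\mathbb E_{<0}\Phi j_0\|\le CN^2/n^2$.*

*(ii) Let $n\ge\kappa^2$ be a fixed power of $\kappa$. If $N\ge\kappa$ and $0\le v\le n^2/\kappa^3$, then $\|\mathbb E_{\ge-v}\Phi j_0\|$ is negligible.*

*Proof.* (i) Let $U=U_1U_0$, and let $Y_0$ be the normalized trace of $U^\dagger j_0U$ over sites 0 and 1. It acts on the stack and has rank at most 4. Its pull-back through the negative sites is $\mathbb E_{<0}\Phi j_0$.

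Now $\|Y_0\|^2=(UY_0U^\dagger,j_0)$, and $j_0$ is traceless on each of its two sites. Two applications of the first bound in Lemma 2 prove (i).

(ii) Each $\Phi_n^{-1}$ preserves support in $[-v,\infty)$. Hence $\mathbb E_{\ge-v}\Phi_n=\mathbb E_{\ge-v}\Phi_n\mathbb E_{\ge-v}$. These maps are contractions, so we may take $N=\kappa$. Put $f(v)=\|\mathbb E_{\ge-v}\Phi j_0\|^2$ and fix an integer $p$.

Suppose first that $v\le p$. On the finite window $[-v,1]$, the map $\mathbb E_{\ge-v}\Phi_n$ converges as $n\to\infty$ to the average of $\pi$ rotations about a uniformly random axis. That average multiplies vector operators by $-1/3$. For large $n$, each map therefore reduces the norm of a vector operator by at least half, and $f(v)\le4^{-\kappa}$.

For general $v$, define $B_v(X,X')$ as follows. Pull both operators back through $v$ new sites, trace out the stack, and take the inner product. Then $|B_v(X,X')|\le\|X\|\|X'\|$, and $f(v)=B_v(X,X)$ with $X=U^\dagger j_0U$. Moreover,

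$$(B_{v+1}-B_v)(X,X')=B_v(\mathcal TX-X,\mathcal TX')+B_v(X,\mathcal TX'-X')+\sum_\alpha B_v(\mathcal T_\alpha X,\mathcal T_\alpha X').$$

By Lemma 2, the $p$-th forward difference obeys $|\Delta^pf(v)|\le C_p(\kappa/n)^{2p}$ for all $v$. Newton's interpolation formula now gives

$$f(v)\le\sum_{k<p}\binom vk2^k4^{-\kappa}+\binom vpC_p\Big(\frac\kappa n\Big)^{2p}=O(\kappa^{-p}).\qquad∎$$

#### B. Construction of g

Put $K=\kappa^{2q}$, so that $\ell=K^q$. For $i=1,\dots,q$, let $m_i=K^2\kappa^{(q+5)i}$. *Level* $i$ consists of $K\kappa$ auxiliary spins, with dimensions $m_i+1,\dots,m_i+K\kappa$. All dimensions are distinct, and the total number of spins is $\lesssim1$.

For $\mathbf k\in\{0,\dots,K-1\}^q$, let $\Phi_{\mathbf k}$ be the product of the maps of the first $k_i\kappa$ spins in every level $i$. Let $\bar\Phi$ be the average of $\Phi_{\mathbf k}$ over $\mathbf k$.

Apply (b) with $d=\kappa n^2$. Up to negligible errors, a product of distinct maps from levels $\le i$ enlarges supports by at most $w_i=5K\kappa^2m_i^2$. The same holds for its inverse. With $w_0=0$, we have

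$$K^i\le m_i^2\le w_i\lesssim K^i,\qquad w_{i-1}\le5\kappa^{-8}m_i^2 .$$

Order each product $\Phi_{\mathbf k}$ by decreasing dimension. Let $\tilde{\mathbf g}$ be the average over $\mathbf k$ of the sum in (S4). Define

$$w=w_q,\qquad \mathbf g=\mathbb E_{[-w,0]}\,\tilde{\mathbf g}.$$

This is a Hermitian, traceless vector operator. The component $g^z$ is real because $R$ and $L^z$ are real.

By (b), the tail of $\tilde g$ beyond a distance $y\ge w$ is at most $e^{-\kappa y/w}$ times a fixed power of $\kappa$. Also, $\mathcal A_0$ has norm $O(y)$ on operators supported on $y$ consecutive sites. Hence $g-\tilde g$ and $\hat\jmath-\bar\Phi j_0$ are negligible.

#### C. Proof of Eq. (6)

Only $|x|\le w+2$ contribute, so negligible errors may be dropped. We must bound the average of $\sum_x|(\Phi_{\mathbf k}j_0,\Phi_{\mathbf k'}j_x)|$ over independent $\mathbf k$ and $\mathbf k'$. The case $\mathbf k=\mathbf k'$ has probability $1/\ell$ and gives the value $1/8$.

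Otherwise, let $i$ be the highest level at which $\mathbf k$ and $\mathbf k'$ differ. This has probability at most $K^{i-q}$. By symmetry, assume $k_i>k_i'$. Common factors cancel and leave $(\Phi j_0,\Psi j_x)$. Here $\Phi$ is a product of at least $\kappa$ maps of level $i$. The map $\Psi$ and its inverse enlarge supports by at most $v=w_{i-1}$.

If $x\ge-v-1$, then $\Psi j_x$ is supported in $[-2v-1,\infty)$. The term is negligible by Lemma 3(ii).

If $x<-v-1$, then $\Psi j_x$ is supported on the negative sites. We may replace $\Phi j_0$ by $Y=\mathbb E_{<0}\Phi j_0$. Since $Y$ is the pull-back of an operator on the stack, it commutes with $\Phi O$ for every $O$ on the negative sites. So $\Phi^{-1}Y$ is supported in $[0,\infty)$, and $\Psi^{-1}\Phi^{-1}Y$ is supported to the right of $x+1$. Therefore

$$|(Y,\Psi j_x)|=|(\Psi^{-1}\Phi^{-1}Y,\Phi^{-1}j_x)|\le\|Y\|\,\|\mathbb E_{>x+1}\Phi^{-1}j_x\|\lesssim K^{-2i},$$

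by Lemma 3(i) and its mirror image.

Only $O(w_i)$ such terms are not negligible, so their sum is $\lesssim K^{-i}$. Level $i$ thus contributes $\lesssim K^{i-q}K^{-i}=1/\ell$. Summing over the $q$ levels proves (6).

### III. Sensitivity of the dressing

#### A. An out-of-time-order bound

**Lemma 4.** *Take a stack with dimensions $n_1>\dots>n_N=n\ge3$. Give $T$ and $\tilde T$ different probes. Let $T^{\rm out}=U^\dagger TU$ be the pull-back through any number of sites. Then, for all real $u$ and $u'$,*

$$\|[T^{\rm out}(u),\tilde T(u')]\|\le CN^4(\log n_1)^2/n .$$

The bound does not depend on the number of sites. We encode the two operators in projections, as in the Grassmannian model of loop groups [15]. We then show that the ranges of these projections have a very large intersection.

*Step 1: projections.* Write $\theta_a=1-\Pi_a+b_a\Pi_a$, where $\Pi_a=(1-R_a)/2$ and $b_a=(2u-in_a)/(2u+in_a)$. The projection $\Pi_a$ has rank $n_a-1$ on the probe and spin $a$. The function $b_a$ vanishes at $z_a=in_a/2$.

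Let $H^2$ be the vector-valued Hardy space of the upper half-plane. For $\Theta=T$, $T^{\rm out}$ or $\tilde T$, let $Q_\Theta$ project onto the orthogonal complement of $\Theta H^2$ in $H^2$. Its kernel is

$$Q_\Theta(u,v)=\frac{i}{2\pi}\,\frac{1-\Theta(u)\Theta(v)^\dagger}{u-v}.\tag{S5}$$

Put $T_{<a}=\theta_1\cdots\theta_{a-1}$ and $e_a(u)=\sqrt{2n_a/\pi}\,/(2u+in_a)$, a function of unit norm. Telescoping gives

$$Q_T(u,v)=\sum_ae_a(u)\overline{e_a(v)}\;T_{<a}(u)\,\Pi_a\,T_{<a}(v)^\dagger,\tag{S6}$$

and similarly for $\tilde T$.

The function $e_a$ is proportional to the reproducing kernel at $z_a$. So $e_a\otimes\ker\Theta(z_a)^\dagger$ lies in the range of $Q_\Theta$. The dimensions $n_a$ are distinct, so only the factor $\theta_a$ is singular at $z_a$. Comparing dimensions with (S6) shows that the range is the direct sum of these spaces.

Let $\mathcal K$ be the span of the $e_a$. Set $Q=Q_{T^{\rm out}}$ and $\tilde Q=Q_{\tilde T}$, each acting on its own copy of $\mathcal K\otimes\mathbb C^2$. In this proof, traces and dimensions are normalized on the stack and the sites, but not on these two copies.

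*Step 2: the intersection.* The intersection of the two ranges contains the direct sum, over $a$ and $a'$, of

$$e_a\otimes e_{a'}\otimes\big(\ker T^{\rm out}(z_a)^\dagger\cap\ker\tilde T(z_{a'})^\dagger\big).$$

Let $M(u)$ be the product of the factors $u+iP$ between the probe of $T$ and the sites, with the rightmost site first. By (S1), $T^{\rm out}M^{\rm out}=MT$. The operator $M(z_a)$ is invertible because $n_a\ge3$. It does not act on the stack, so it commutes with $\tilde T$. Replacing $T^{\rm out}$ by $T$ therefore leaves the dimension of each summand unchanged.

The space $\ker T(z_a)^\dagger$ is the image of $\operatorname{ran}\Pi_a$ under the inverse of $T_{<a}(z_a)^\dagger$. It involves only the first probe and the spins $\le a$. Likewise, $\ker\tilde T(z_{a'})^\dagger$ involves only the second probe and the spins $\ge a'$. There are three cases.

- If $a<a'$, the two conditions concern different tensor factors. The dimension is $(1-1/n_a)(1-1/n_{a'})$.
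- If $a>a'$, reorder the stack using (S1). The same unitary reorders $\tilde T(u)=T(-u)^{-1}$. The dimension is again $(1-1/n_a)(1-1/n_{a'})$.
- If $a=a'$, remove the two invertible factors, which act on disjoint sets of spins. What remains is the intersection of the ranges of $\Pi_a$ for the two probes. It contains the multiplet of total spin $s_a-1$, so its dimension is at least $1-2/n_a$.

Put $\mu=\sum_a(1-1/n_a)$, and let $E$ project onto the intersection of the ranges. We have shown that

$$\operatorname{Tr}E\ge\mu^2-N/n^2.\tag{S7}$$

*Step 3: the overlap.* Let $\rho$ and $\tilde\rho$ be the partial traces of $Q$ and $\tilde Q$ over their own copies of $\mathcal K\otimes\mathbb C^2$. Then $\operatorname{Tr}Q\tilde Q=\langle\rho\tilde\rho\rangle$. By (S6), $\langle\rho\rangle=\langle\tilde\rho\rangle=\mu$.

For real $u$, a direct computation gives

$$\operatorname{tr}_{\rm probe}\big(\theta_a\sigma^\alpha\theta_a^\dagger\big)=\frac{16L_a^\alpha}{4u^2+n_a^2}.$$

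This has operator norm at most $8/n$. Each conjugation in (S6) acts on an operator that is trivial on the spin concerned, so it changes the trace over the probe by $O(1/n)$. Hence $\rho-\mu$ and $\tilde\rho-\mu$ are $O(N^2/n)$, and

$$\operatorname{Tr}Q\tilde Q\le\mu^2+CN^4/n^2 .$$

Now $[Q,\tilde Q]=[Q-E,\tilde Q-E]$. Together with (S7), this gives

$$\|[Q,\tilde Q]\|^2\le4\,(\operatorname{Tr}Q\tilde Q-\operatorname{Tr}E)\le CN^4/n^2.\tag{S8}$$

*Step 4: from projections to operators.* Evaluation at a real point $u$ is a functional on $\mathcal K$. Its squared norm is

$$k(u)=\sum_a|e_a(u)|^2\le CN\min\big(1/n,\ 1/|u|,\ n_1/u^2\big).$$

Let $X$ act trivially on the copy of $\mathcal K\otimes\mathbb C^2$ that belongs to $\Theta$. By (S5),

$$\|[\Theta(u)\Theta(v)^\dagger,X]\|\le2\pi|u-v|\sqrt{k(u)k(v)}\;\|[Q_\Theta,X]\|.$$

The prefactor is $O(N)$ in each of three cases: $|u|,|v|\le2n$; $v=2u$; and $|u|\ge n_1$ with $v\to\infty$. Any real $u$ is joined to $\infty$ by $O(\log n_1)$ such steps.

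Since $\Theta$ is unitary on the real line and $\Theta(\infty)=1$, the Leibniz rule gives

$$\|[\Theta(u),X]\|\le CN\log n_1\,\|[Q_\Theta,X]\|.$$

Apply this once to $T^{\rm out}$ and once to $\tilde T$, and use (S8). ∎

#### B. Proof of Eq. (7)

The operator $\tilde g$ is an average of sums of $\lesssim1$ terms of the form

$$X=\Phi_{n_1}\cdots\Phi_{n_{N-1}}\Lambda_{n_N,0},\qquad n_1>\dots>n_N .$$

Since $g-\tilde g$ is negligible, it suffices to bound the commutators of each such $X$ for $-w-1\le x\le0$.

The operator $X$ is the pull-back of $L_N$ from site 0. Let $X'$ be its pull-back through finitely many sites. We have $R_N=T_{<N}(0)^\dagger T(0)$. Each site meets spin $N$ last, so that spin does not affect the pull-back of $T_{<N}$. Apply Lemma 4 to the stacks of length $N$ and $N-1$, and multiply by $n_N$. This gives

$$\|[\tilde T(u),X']\|\lesssim1\qquad\text{for all real }u.\tag{S9}$$

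*Single sites.* Pull back through the sites to the right of $x$ to obtain $X'$. Later steps of the pull-back commute with $\sigma_x^\alpha$. Hence

$$\|[\sigma_x^\alpha,X]\|=\|[\sigma^\alpha_x,\,U_x^\dagger X'U_x-X']\|\le2\|[X',U_x]\|\lesssim1 .$$

The squares sum to $\lesssim w\lesssim\ell$. The same estimate gives $\|[P_0,X]\|\lesssim1$, because $X$ acts trivially on site 1.

*Bonds.* For $x\le-1$, pull back through the sites to the right of $x+1$ to obtain $X'$. Call spin $a$ *small* if $n_a^2<|x|/(2N\kappa)$, and *large* otherwise.

The small spins come last in the stack, and their ranges $\kappa n_a^2$ add up to less than $|x|/2$. By Lemma 1, $X'$ acts trivially on them, up to a negligible error. From now on we may therefore build $\tilde T$ and $U_x$ from the large spins only, and (S9) still holds. If there are no large spins, the commutator with $P_x$ is negligible.

Let $n_*$ be the least dimension of a large spin, so that $1/n_*^2\lesssim1/|x|$. The function $h(u)=[\tilde T(u),X']$ is rational and bounded at infinity. It is analytic in the upper half-plane. Its quotient by $\prod b_a$, taken over the large spins, is analytic in the lower half-plane.

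The maximum principle and (S9) give $\|h(u)\|\lesssim1$ on the disc $|u|\le n_*/(4N)$. Cauchy's estimate then gives $\|[U_x',X']\|\lesssim1/n_*$. Also, $U_x'$ has operator norm at most $4N/n_*$.

Put $V=U_{x+1}U_x$. The swap $P_x$ commutes with $X'$, so (S2) and the Leibniz rule give

$$\|[P_x,X]\|=\big\|\big[[V,P_x]V^\dagger,X'\big]\big\|\lesssim1/n_*\lesssim|x|^{-1/2}.$$

The squares sum to $\lesssim\log w\lesssim1$. This proves (7) and completes the proof of the Proposition.

### IV. Bounds on the diffusivity

#### A. Variational inequalities

Let $\mathcal J$ be the sum of $j^z$ over all bonds along the chains. Exchange noise adds only the gradient current $\nu(S^z_x-S^z_{x+1})$. Interchain currents do not move spin along $x$. The continuity equation therefore gives the Green-Kubo formula

$$D(\lambda)=\nu+4\chi,\qquad\chi=\big(\mathcal J,(\lambda-\mathcal L)^{-1}\mathcal J\big).$$

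From here on, inner products and the form $\mathcal E$ of translation-invariant sums are taken per site. We work on a large torus. The infinite-volume limit exists by the Lieb-Robinson bound for Lindblad dynamics [16], and our estimates are uniform in the volume.

On Hermitian operators, write $\lambda-\mathcal L=\mathcal B-\mathcal A$. Here $\mathcal A=i[H,\cdot]$ is antisymmetric, and $\mathcal B$ is symmetric and positive. Put $\|O\|_\pm^2=(O,\mathcal B^{\pm1}O)$. For $Z=(\mathcal B-\mathcal A)^{-1}\mathcal J$, we have $\chi=\|Z\|_+^2$. For any $F$, and any $G$ orthogonal to $\mathcal J$,

$$\chi=(\mathcal J+\mathcal AG,Z)+(G,\mathcal BZ),\qquad(\mathcal J,F)=(Z,\mathcal BF)+(Z,\mathcal AF).$$

The Cauchy-Schwarz inequality gives the standard bounds [17]

$$\frac{|(\mathcal J,F)|}{\|F\|_++\|\mathcal AF\|_-}\le\sqrt\chi\le\|G\|_++\|\mathcal J+\mathcal AG\|_- .\tag{S10}$$

To prove (5), use $P_bj_bP_b=-j_b$. It gives $|(j_b,O)|\le\|j_b\|\,\|[P_b,O]\|/2$. Since $\|j_b\|^2=1/8$, it follows that $(\mathcal J,O)^2\le\|O\|_+^2/(16\nu)$. Taking $O=Z$ gives $\chi\le1/(16\nu)$.

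Now assume the hypotheses of the theorem. Choose the least $\kappa$ with $\ell\ge\Gamma^{-2/3}$. For small $\Gamma$ we then have $\ell\le2\Gamma^{-2/3}$, and also $\nu\le\Gamma\ell$. We use three facts.

1. If $O$ is the sum over all chains of one traceless single-chain operator, then $\|O\|_+^2\le C\Gamma\,\mathcal E(O)$. This follows from $\|O\|^2\le\mathcal E(O)$ and $\nu\le\Gamma\ell$.

2. If $O$ has zero diagonal in the $\sigma^z$ basis, then $\|O\|_-^2\le\|O\|^2/\Gamma$. Indeed, such operators form an invariant subspace of $\mathcal B$, on which $\mathcal B\ge\lambda+2\gamma$.

3. For $O$ as in fact 1, the interchain part of $\mathcal AO$ is
$$J_\perp\sum_{\pm}\sum_{x,y,\alpha}i[S^\alpha_{x,y},O_y]\,S^\alpha_{x,y\pm1}.$$
For each sign the terms are orthogonal, so the norm is at most $C\Gamma\,\mathcal E(O)^{1/2}$. Every term has zero diagonal. For $\alpha=z$ this is due to the commutator, and otherwise to the last factor.

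We also use a consequence of the Cauchy-Schwarz inequality. If $O$ is supported on $d$ consecutive sites, the sum of its translates has $\mathcal E\le(d+1)\,\mathcal E(O)$.

#### B. Upper bound

Let $G$ be the sum of all translates of $g^z$. By (7), $\mathcal E(G)\lesssim\ell^2$.

The operators $G$ and $H$ are real, while $\mathcal J$ is imaginary. So $G$ is orthogonal to $\mathcal J$. For the same reason, $\mathcal J+\mathcal AG$ is imaginary and Hermitian, and thus has zero diagonal.

By (6) and fact 3, $\|\mathcal J+\mathcal AG\|\lesssim\ell^{-1/2}+\Gamma\ell$. Then (S10) gives

$$\sqrt\chi\lesssim\Gamma^{1/2}\ell+(\Gamma\ell)^{-1/2}\lesssim\Gamma^{-1/6}.\tag{S11}$$

#### C. Lower bound

We use an almost conserved bilinear operator, in the spirit of Ref. [18], and dress its two factors separately, as in Ref. [5]. For vector densities $\mathbf a,\mathbf b$ and a kernel $\zeta$, write

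$$\zeta[\mathbf a,\mathbf b]=\sum_x\sum_{r\ge1}\zeta(r)\,(\mathbf a_x\times\mathbf b_{x+r})^z ,$$

summed over all chains.

Let $W=10w$ and $\varphi(r)=\varphi_0(r/W)$. Here $\varphi_0$ is smooth, equal to 1 on $[0,1]$ and equal to 0 on $[2,\infty)$. Put $\psi(r)=\varphi(r+1)-\varphi(r)$ and $\psi_-(r)=\psi(r-1)$. Both kernels are supported in $[W,2W]$. They are $O(W^{-1})$, and their differences are $O(W^{-2})$.

The truncated Yangian generator $\mathcal Y=\varphi[\mathbf S,\mathbf S]$ satisfies

$$\mathcal A_0\mathcal Y=\psi[\mathbf S,\mathbf j]-\psi_-[\mathbf j,\mathbf S].$$

This follows by summation by parts. The only additional term comes from the commutator of $\mathbf S_x\times\mathbf S_{x+1}$ with its own bond. It is proportional to $\mathbf S_x-\mathbf S_{x+1}$ and sums to zero.

Let $\nabla\mathbf a_x=\mathbf a_{x-1}-\mathbf a_x$ and $\hat{\mathbf s}=\mathbf S+\nabla\mathbf g$. Then $\mathcal A_0\hat{\mathbf s}=\nabla\hat{\mathbf j}$. Define

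$$F=\mathcal Y+\psi[\mathbf S,\mathbf g]-\psi_-[\mathbf g,\hat{\mathbf s}].$$

Using $\mathcal A_0\mathbf g=\hat{\mathbf j}-\mathbf j$ and $\psi[\nabla\mathbf a,\mathbf b]=-\psi_-[\mathbf a,\nabla\mathbf b]$, we find

$$\mathcal A_0F=\psi[\hat{\mathbf s},\hat{\mathbf j}]-\psi_-[\hat{\mathbf j},\hat{\mathbf s}].\tag{S12}$$

In every term with kernel $\psi$ or $\psi_-$, the two factors are traceless and far apart compared with their supports. We need four properties of $F$.

*Overlap.* Only the $r=1$ term of $\mathcal Y$ overlaps with the current. So $(\mathcal J,F)=1/8$.

*Zero diagonal.* Each term of (S12) has the form $a^xb^y-a^yb^x$, with disjoint supports. A transverse component of a vector operator changes the magnetization of its support by $\pm1$, so it has zero diagonal. With fact 3, this shows that $\mathcal AF$ has zero diagonal.

*Time derivative.* Put $N_a=\sum_x|\langle a^z_xa^z_0\rangle|$. The separation of supports makes four-point traces factorize, which gives

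$$\|\zeta[\mathbf a,\mathbf b]\|^2\le C\,N_aN_b\sum_r\zeta(r)^2 .$$

We have $N_S=1/4$ and $N_{\hat\jmath}\lesssim1/\ell$. Also, $N_g\le(2w+1)\|g\|^2\lesssim\ell^2$. In the terms of (S12) that contain $\nabla\mathbf g$, move the difference onto the kernel. Then

$$\|\mathcal A_0F\|^2\lesssim\ell^{-1}\cdot\ell^{-1}+\ell^{-3}\cdot\ell^2\cdot\ell^{-1}\lesssim\ell^{-2}.$$

*Influence.* The operator $\mathcal Y$ consists of Pauli strings of weight two, and $\|\mathcal Y\|^2=O(W)$. Each commutator $[P_x,\mathcal Y]$ has norm $O(1)$, since only the $r=1$ term and the differences $\psi$ survive in it. Hence $\mathcal E(\mathcal Y)\lesssim\ell$.

The rest of $F$ is a sum of translates of products $gB$. Here $B$ is a sum of $S$ or $\hat s$ weighted by $\psi$ or $\psi_-$. Summation by parts and (7) give $\|B\|^2\le\mathcal E(B)\lesssim1/\ell$. Since the supports are separated,

$$\mathcal E(gB)=\mathcal E(g)\|B\|^2+\|g\|^2\mathcal E(B)\lesssim1 .$$

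Each product is supported within $O(W)$ sites, so $\mathcal E(F)\lesssim\ell$.

Facts 1–3 now give

$$\|F\|_++\|\mathcal AF\|_-\lesssim(\Gamma\ell)^{1/2}+\Gamma^{-1/2}\ell^{-1}\lesssim\Gamma^{1/6}.$$

By (S10), $\Gamma^{-1/6}\lesssim\sqrt\chi$. Together with (S11), this determines $D(\lambda)=\nu+4\chi$ to be $\Gamma^{-1/3}$ within a factor $\Gamma^{\pm c/q}$, where $c$ is an absolute constant. Choosing $q>c/\varepsilon$, and then $\Gamma_0$ small enough, proves the theorem. ∎
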